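# Rigorous renormalization approach to the antiferromagnetic XY and clock models on the Union Jack lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using a convergent real-space renormalization group, we prove that the antiferromagnetic XY model on the Union Jack lattice has a low-temperature phase with chiral long-range order and spin quasi-long-range order. The same holds for the $q$-state clock model when $q$ is a large multiple of 3 and $CJ/q^2\le T\le cJ$. This phase is described by two copies of the compactified boson conformal field theory. We obtain the central charge, the whole spectrum of scaling dimensions, multipoint spin correlations and the associated operator product coefficients. We also prove that the dual representation replaces the coupling $K$ by $q^2/K$.

## I. Introduction

In a fully frustrated XY model, a continuous spin angle is coupled to a discrete chirality, and both can order. On the Union Jack (UJ) lattice, Monte Carlo simulations indicate a Berezinskii–Kosterlitz–Thouless transition and, at a lower temperature, a chiral transition [2].

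Homma, Morita and Kawashima [1] set out to find the conformal field theory (CFT) of this model. To make tensor network renormalization feasible, they replaced the XY spins by 6-state clock spins. They found numerically an Ising chiral transition and a phase with quasi-long-range order (QLRO) and central charge $c\approx1$. The first eight scaling dimensions supported their conjecture that this phase is a compactified boson, with $K\leftrightarrow q^2/K$ under duality. Its operator product expansion (OPE) coefficients, and the XY model itself, remained out of reach.

The closest rigorous results concern ferromagnets. Fröhlich and Spencer proved QLRO for the XY and large-$q$ clock models [3]; see [4] for newer XY proofs. Following renormalization group (RG) work on Coulomb gases and height models [5], a recent preprint obtains the low-temperature spin-field limit of the XY and Villain models [6]. Park and Wu obtain the infinite-volume two-point asymptotics of the Villain model, and conjecture the multipoint formula [7]. Frustration destroys the positivity of the dual weights and the Ginibre inequalities, and it adds domain walls coupled to a massless field. We know of no earlier proof of QLRO in a fully frustrated XY model.

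We study

$$H=J\sum_{\langle v,v'\rangle}\cos(\theta_v-\theta_{v'}),\qquad \theta_v\in\frac{2\pi}{q}\mathbb Z_q,\tag{1}$$

on the UJ lattice, with $J>0$ and $q\in\{3,6,9,\dots,\infty\}$. The value $q=\infty$ means the XY model. We establish the following phase diagram, with constants independent of $q$.

| Temperature | Phase |
|---|---|
| $T\le cJ/q^2$ | Spin and chiral long-range order (LRO) |
| $CJ/q^2\le T\le cJ$ | Chiral LRO and spin QLRO: two copies of the $c=1$ boson |
| $T\ge CJ$ | Disordered |

The middle row is the main result. It proves the CFT description and the duality proposed in [1], including the XY model that motivated that work. It also shows that for large $q$ the chiral order survives the loss of spin LRO, the reverse of the order found numerically for $q=6$. We do not compute the constants, and we do not claim that the middle row is nonempty at $q=6$.

Our method is a polymer RG in the tradition of Brydges and Yau [8]. The use of conditional expectations and the regulator (7) are taken from Shen's work on the dipole gas [9]. Sending a small polymer to a single location resembles the reblocking in [10]. We add a norm that needs no smoothness and that sums over configurations of vortices and walls. This lets us treat vortices, walls and clock discreteness together, in the original spin variables.

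Section II constructs the RG. Section III derives the conformal data and the phase diagram, and Section IV discusses what remains open. The appendices prove the estimates for one RG step.

## II. Polymer renormalization

Put $\beta=1/T$ and

$$\tau=\frac TJ+\frac{J}{q^2T}.$$

We take $\tau$ small, and $o(1)$ refers to $\tau\to0$.

### A. Construction of the partition function

Let $A_8=\mathbb Z^2$ be the eight-coordinated sites and $B_4$ the plaquette centres. We work on an $N_1\times N_2$ torus with $N_1,N_2$ even. The symbol $\doteq$ means equality up to a factor $e^{aN_1N_2}$ with $a$ independent of the torus.

The *star* of $x\in A_8$ consists of the eight triangles at $x$. After dropping a constant,

$$H=\sum_{x\in A_8}H_x,\qquad H_x=\frac J8\sum_{\triangle\subset\mathrm{star}(x)}\Big|\sum_{v\in\triangle}e^{i\theta_v}\Big|^2.\tag{2}$$

Set $\epsilon_x=(-1)^{x_1+x_2}$ on $A_8$ and $\epsilon=0$ on $B_4$. The ground states, of one star or of the whole lattice, are the rotations of $\theta^\sigma_v=2\pi\sigma\epsilon_v/3$ with $\sigma=\pm1$.

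The local chirality $\chi_x=\epsilon_x\sum_{v\in B_4,\,v\sim x}\sin(\theta_x-\theta_v)$ equals $2\sqrt3\,\sigma$ in these states. Introduce signs $\sigma_x$ on $A_8$, with weight $p_x=1,\frac12,0$ when $\sigma_x\chi_x$ is positive, zero, negative. These weights sum to one over $\sigma_x$. Now write

$$\theta_v=[\varphi_v]+2\pi\sigma_v\epsilon_v/3,\qquad\varphi_v\in\mathbb R/2\pi\mathbb Z,$$

where $[\cdot]$ rounds to the nearest multiple of $2\pi/q$. There is no rounding if $q=\infty$.

Let $u,s$ be small parameters, to be tuned, and set $b=\beta J/(2-4s)$. A *configuration* is $\omega=(\varphi,\xi,\sigma)$, where $\xi$ is an antisymmetric real edge field with $\xi/\sqrt b\equiv d\varphi\pmod{2\pi}$ and $d$ is the lattice gradient. Let $\nu$ be Lebesgue measure in $\varphi$ times counting measure in $\xi$ and $\sigma$.

There are two kinds of *defect*:

- a *vortex* is a triangle around which $\xi$ has nonzero circulation;
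- a *wall* is an edge $xy$ between $A_8$ sites with $\sigma_x\ne\sigma_y$.

A region without defects is *clean*. Define

$$\tilde H_x=H_x+\frac18\sum_{y:\,xy\text{ wall}}(H_y-H_x),$$

$$w_x=p_x\,e^{-\beta\tilde H_x}\prod_{e\subset\mathrm{star}(x)}\mathbf 1(|\xi_e|<\pi\sqrt b)\prod_{y:\,xy\text{ wall}}\mathbf 1(p_y>0).$$

We have $\sum\tilde H_x=H$, and the first product selects one $\xi$ for almost every $\varphi$. The second product is redundant in $\prod_xw_x$. Hence $Z\doteq\int d\nu\prod_xw_x$.

Let $\mathcal E_x=\frac14\sum_{\triangle\subset\mathrm{star}(x)}\sum_{e\subset\triangle}\xi_e^2$, so that $\sum_x\mathcal E_x=\|\xi\|^2$. Let $\mathbf 1_x$ indicate that the star of $x$ is clean. With $d\mu=e^{-\|\xi\|^2/2}d\nu$ and a constant $\bar{\mathcal E}$ specified below,

$$Z\doteq\int d\mu\prod_x(\mathbf 1_x+k_x),\qquad k_x=e^{u-s\bar{\mathcal E}}\,w_x\,e^{\mathcal E_x/2}-\mathbf 1_x.\tag{3}$$

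Fix an integer $L\ge100$ and put $\ell_j=2L^j$. Distances between sets are taken in the sup norm. For $X\subset A_8$, let $X^r$ be its closed $r$-neighbourhood in the plane or torus, and let $D_j(x)=\{x\}^{\ell_j}$. A *$j$-polymer* is a finite nonempty subset of $A_8$ connected by steps of length at most $5\ell_j$. We maintain the identity

$$Z\doteq\int d\mu\sum_{X\subset A_8}\mathbf 1(\text{all defects lie in }X^{\ell_j})\prod_{Y}\Phi_j(Y),\tag{4}$$

where $Y$ runs over the maximal $j$-polymers in $X$. The *activity* $\Phi_j(Y)$ depends only on $\omega$ in $Y^{\ell_j}$. Expanding (3) gives (4) for $j=0$, with

$$\Phi_0(Y)=\mathbf 1(\text{each defect in }Y^{\ell_0}\text{ has both its }A_8\text{ vertices in }Y)\prod_{x\in Y}k_x.$$

We call an activity *symmetric* if, like $\Phi_0$, it is real and respects the following operations:

- translations, with $\sigma\to-\sigma$ for odd ones;
- quarter turns about $A_8$ sites;
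- the conjugation $\omega\to-\omega$;
- global shifts of $\varphi$ by $2\pi/q$, or by any angle if $q=\infty$.

### B. Partition function in the dual representation

For $q<\infty$, the dual network of [1] sums the Boltzmann weight over $\mathbb Z_q$-valued edge differences that add to zero around each triangle. We omit its constant normalization per triangle. On a torus these edge fields can have any holonomy $a\in\mathbb Z_q^2$. Each comes from exactly $q$ spin configurations with boundary twist $a$, so

$$Z_{\rm dual}=\frac1q\sum_{a\in\mathbb Z_q^2}Z^{(a)}.\tag{5}$$

Locally, a twist is a shift of $\varphi$ by a multiple of $2\pi/q$. Everything below therefore applies to each $Z^{(a)}$, with the same local activities.

### C. Renormalization step

For a real function $f$ on a vertex set $U$, put $\omega+f=(\varphi+f/\sqrt b,\xi+df,\sigma)$. This preserves $\nu$ and all defects. The associated conditional expectation of $\mu$ is

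$$E_UF(\omega)=\frac{\int F(\omega+f)\,e^{-\|\xi+df\|^2/2}\,\mathcal Df}{\int e^{-\|\xi+df\|^2/2}\,\mathcal Df},\tag{6}$$

with $\mathcal Df$ Lebesgue measure on $\mathbb R^U$. If $U$ is the whole torus, the constant mode is integrated over one period.

Let $P_U$ be the orthogonal projection onto the gradients $df$. Under $E_U$, the field $\xi$ is Gaussian with mean $\xi_U=(1-P_U)\xi$ and covariance $P_U$. Appendix A fixes a constant $\gamma\in[\frac12,1)$. For an edge set $S$, Gaussian integration gives $E_Ue^{\gamma\|\xi\|_S^2/2}=N_{S,U}G_{S,U}$, where

$$N_{S,U}=\det(1-\gamma1_SP_U1_S)^{-1/2},\qquad G_{S,U}=\exp\Big[\tfrac12\max_{f\in\mathbb R^U}\big(\gamma\|\xi_U+df\|_S^2-\|df\|^2\big)\Big].\tag{7}$$

For a $j$-polymer $X$, let $S$ be the edges in $X^{\ell_j}$ and $U$ the vertices interior to $X^{2\ell_j}$. A *label* $\lambda$ specifies all circulations and walls in $X^{\ell_j}$. Let $|X|_j$ be the least number of squares of side $2\ell_j$ covering $X$, and let $\#X$ be its cardinality. For a large constant $\Gamma$, define

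$$\|\Phi(X)\|=\sum_\lambda\ \sup_{\omega\text{ with label }\lambda}\frac{E_U|\Phi(X)|}{G_{S,U}},\qquad\|\Phi\|=\ell_j^2\sum_{X\ni0}\frac{\Gamma^{|X|_j}}{\#X}\|\Phi(X)\|.\tag{8}$$

Each activity is measured at its own scale. Call $X$ *small* if $|X|_j=1$, and *large* otherwise. One RG step consists of two exact operations.

**Regrouping.** Assign to each large polymer its own set of sites. Assign to each small polymer $X$ one of its points, summing over the choices with weight $1/\#X$. For a $(j+1)$-polymer $Y$, let $\tilde\Phi(Y)$ be the resulting sum of $\prod_i\Phi_j(X_i)$ over families with mutual distances greater than $5\ell_j$ whose assigned sets have union $Y$. Each term carries the indicator that all defects in $Y^{\ell_{j+1}}$ lie in $\bigcup_iX_i^{\ell_j}$. Then (4) holds at scale $j+1$ with $\tilde\Phi$. A singleton $Y=\{x\}$ can arise only from one small polymer.

**Averaging.** Consider a label $\lambda$ of $\tilde\Phi(\{x\})$ with zero total circulation. Its defects lie in $\{x\}^{3\ell_j}$. Choose a $2\pi\sqrt b\,\mathbb Z$-valued edge field $m_\lambda$ inside that square with the prescribed circulations. Choose also the sign function $\sigma_\lambda$ that has the prescribed walls and equals 1 outside the square.

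The map $\omega\mapsto(\varphi,\xi+m_\lambda,\sigma\sigma_\lambda)$ preserves $\nu$. It sends the configurations clean in $D=D_{j+1}(x)$ bijectively to those with label $\lambda$. No other factor in (4) depends on the interior of $D$. We may therefore replace the sum of these neutral terms by

$$\mathbf 1(D\text{ clean})\;E_{(j+1)}\sum_\lambda\tilde\Phi(\{x\};\varphi,\xi+m_\lambda,\sigma\sigma_\lambda)\,e^{-\langle\xi,m_\lambda\rangle-\|m_\lambda\|^2/2}.\tag{9}$$

Here $E_{(j)}$ is (6) for the interior of $D_j(x)$ when $j\ge1$, and $E_{(0)}$ is the identity. All other terms are kept as they are. This defines $\Phi_{j+1}$. Two choices of $m_\lambda$ differ by a shift of the integration variable in (9), so $\Phi_{j+1}$ is again symmetric.

Let $\mathcal L_j$ be the linear part of the step. Its noncontracting directions are the singleton activities

$$V_j(u,s)(\{x\})=\mathbf 1(D_j(x)\text{ clean})\,\big[u+s(E_{(j)}\mathcal E_x-\bar{\mathcal E})\big].$$

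The constant $\bar{\mathcal E}$ is the increasing limit, as $U$ exhausts the plane, of the mean of $\mathcal E_x$ for a centred Gaussian with covariance $P_U$.

We choose $L$ large, then $\Gamma$ large, then $\delta$ small, and finally $\tau$ small. Constants $C,c$ are independent of these choices and of $j$. Constants $C_*$ may depend on $L$ and $\Gamma$.

**Proposition 1.** *Let $|u|,|s|\le2\delta$. In the plane, and on the torus while $20\ell_{j+1}\le\min(N_1,N_2)$, the following hold.*

*(a) $\|\Phi_0-V_0(u,s)\|\le C_*\delta^2+o(1)$.*

*(b) If $\|\Phi_j\|\le1/C_*$, then $\|\Phi_{j+1}-\mathcal L_j\Phi_j\|\le C_*\|\Phi_j\|^2$.*

*(c) For all $u',s'$, we have $\mathcal L_jV_j(u',s')=V_{j+1}(u',s')$ and $\|V_j(u',s')\|\le C_*(\ell_j^2|u'|+|s'|)$.*

*(d) For symmetric $W$, we have $\mathcal L_jW=V_{j+1}(\hat u,\hat s)+W'$, with*

$$\|W'\|\le\tfrac14\|W\|,\qquad\ell_j^2|\hat u|+|\hat s|\le\|W\|.$$

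*The numbers $\hat u,\hat s$ depend only on the values of $W$ on small polymers.*

The appendices give the proof. We now tune the parameters.

**Proposition 2.** *There are $|u|,|s|\le2\delta$, independent of the torus, such that $\|\Phi_j\|\le C_*\delta\,2^{-j}$ at all these scales.*

*Proof.* In the plane, write $\Phi_j=V_j(u_j,s_j)+W_j$. Here $(u_0,s_0)=(u,s)$, and $(u_{j+1},s_{j+1})=(u_j+\hat u_j,s_j+\hat s_j)$, with increments obtained from $W_j$ by (d).

Each increment is continuous in $(u,s)$. To see this, use the variables $(\varphi,\xi/\sqrt b,\sigma)$, whose range does not depend on $s$. Only finitely many polymers and labels enter a given $\Phi_j(X)$. By induction, $\Phi_j(X)$ is continuous in $(u,s)$ and bounded by a constant times $e^{\gamma\|\xi\|_S^2/2}$. The bound follows from (A3) and (B3), and continuity follows by dominated convergence because $\gamma<1$. The same argument applies to the integrals defining $\hat u_j,\hat s_j$.

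Let $\Pi_j$ be the nearest-point projection onto the rectangle $\ell_j^2|\hat u|\le\delta2^{-j}$, $|\hat s|\le\delta2^{-j}$. The map

$$(u,s)\mapsto-\sum_{j\ge0}\Pi_j(\hat u_j,\hat s_j)$$

is continuous from $[-2\delta,2\delta]^2$ to itself. It has a fixed point by Brouwer's theorem.

At that point, (a) gives $\|W_0\|\le\delta$. Suppose $\|W_i\|\le\delta2^{-i}$ for $i\le j$. By (d), the projections act trivially up to $j$, so $(u_j,s_j)=-\sum_{i\ge j}\Pi_i(\hat u_i,\hat s_i)$. Then (c) gives $\|\Phi_j\|\le C_*\delta2^{-j}$, and

$$\|W_{j+1}\|\le\tfrac14\delta2^{-j}+C_*\delta^24^{-j}\le\delta2^{-j-1}.$$

The step is local, so small polymers have the same activities on the torus as in the plane. The increments therefore agree, and the same induction applies on the torus. ∎

We may let $\delta\to0$ slowly as $\tau\to0$. Set

$$K=4\pi b=\frac{2\pi J}{T}\,(1+o(1)),\qquad\alpha=\frac{\log(4/3)}{\log L}.$$

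## III. Results

### A. Central charge, scaling dimensions and duality

In the normalization of [1], the compactified boson has partition function

$$\mathcal Z_K(t)=\frac1{\eta(it)^2}\sum_{m,n\in\mathbb Z}e^{-2\pi t\Delta_{m,n}},\qquad\Delta_{m,n}=\frac12\Big(m^2K+\frac{n^2}K\Big),$$

where $\eta(it)=e^{-\pi t/12}\prod_{k\ge1}(1-e^{-2\pi kt})$.

**Theorem 1.** *There is $\tau_0>0$ with the following property. Fix $q$ and $T$ with $\tau\le\tau_0$, and let $f_0$ be the free energy per $A_8$ site. Uniformly for $t=N_2/N_1$ in compact subsets of $(0,\infty)$,*

$$Z=e^{-\beta f_0N_1N_2}\big[2\mathcal Z_K(t)+O(N_1^{-\alpha})\big].\tag{10}$$

*For finite $q$, moreover,*

$$Z_{\rm dual}=e^{-\beta f_0N_1N_2}\big[2\mathcal Z_{q^2/K}(t)+O(N_1^{-\alpha})\big].\tag{11}$$

*Proof.* Stop the RG at the last permitted scale $j$, where $N_1N_2/\ell_j^2$ is bounded. Let $\Lambda$ be the set of all vertices. Let $Z_{\rm sw}$ be the $\mu$-mass of the configurations with $\xi$ a gradient and $\sigma\equiv1$.

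*Nonempty $X$ in (4).* Fix all labels. There remain at most two choices of $\sigma$, and a family of orbits of the shifts $\omega+f$ indexed by two winding numbers. Apply (8) to each polymer, and then Lemma 1 of Appendix A with $U'=\Lambda$ and $S'$ all edges. Each orbit contributes at most

$$Z_{\rm sw}\,e^{-(1-\gamma)\|\xi_\Lambda\|^2/2}$$

times the product, over the polymers $Y$, of $C^{|Y|_j}$ and the corresponding term of $\|\Phi_j(Y)\|$.

Project $\xi_\Lambda$ onto the plane spanned by $dx_1$ and $dx_2$. As the winding numbers vary, this projection runs over a translate of a fixed lattice. The sum over orbits is thus $O(Z_{\rm sw})$, uniformly in the labels. Summing over labels and polymers bounds all terms with $X\neq\emptyset$ by

$$O(Z_{\rm sw})\big[\exp(N_1N_2\ell_j^{-2}\|\Phi_j\|)-1\big]=O(Z_{\rm sw}N_1^{-\alpha}).$$

*Empty $X$.* Here $\sigma$ is constant and $\xi$ has no vortices. Linear functions $k\cdot x$ are harmonic on the UJ lattice, with Dirichlet energy $2|k|^2$ per cell. This term therefore equals

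$$2Z_{\rm sw}\sum_{m,m'\in\mathbb Z}e^{-\pi K(m^2t+m'^2/t)}.\tag{12}$$

To evaluate $Z_{\rm sw}$, integrate out the $B_4$ sites. This leaves the quadratic form with symbol

$$\Omega(k)=7-3\cos k_1-3\cos k_2-\cos k_1\cos k_2=(3+\cos k_1)\big(\cosh E(k_1)-\cos k_2\big),\tag{13}$$

where $\sinh(E(k)/2)=2\sin(k/2)/\sqrt{3+\cos k}$ on $[0,2\pi]$.

For $k_1\ne0$, use $\prod_{k_2}(2\cosh E-2\cos k_2)=e^{N_2E}(1-e^{-N_2E})^2$. For $k_1=0$, use $\prod_{k_2\ne0}(2-2\cos k_2)=N_2^2$. Since $E'(0)=-E'(2\pi)=1$, the Euler–Maclaurin formula gives

$$\sum_{k_1}E(k_1)=\frac{N_1}{2\pi}\int_0^{2\pi}E-\frac{\pi}{3N_1}+O(N_1^{-3}).$$

The Riemann sum of $\log(3+\cos k_1)$ has exponentially small error. Up to relative errors $O(N_1^{-2})$, we get $\prod_{k\ne0}\Omega(k)\doteq\frac12N_2^2\,\eta(it)^4$, and hence

$$Z_{\rm sw}\doteq\sqrt{2\pi bN_1N_2}\,\prod_{k\ne0}\Omega(k)^{-1/2}\doteq\sqrt{K/t}\;\eta(it)^{-2}.$$

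Poisson summation over $m'$ in (12) gives (10).

Summing over twists in (5) lets $m,m'$ range over $\mathbb Z/q$ and supplies a factor $1/q$. The result is $2\mathcal Z_{K/q^2}=2\mathcal Z_{q^2/K}$, which is (11). ∎

Since $Z$ is the trace of an even power of a symmetric transfer matrix, the continuity theorem for Laplace transforms turns (10) into convergence of its rescaled spectrum. The limit has central charge 1 and contains every $\Delta_{m,n}$ with all its descendants, each with twice its bosonic multiplicity. These are the quantities estimated in [1] by the method of Gu and Wen [11].

### B. Correlation functions and OPE coefficients

An *observable of charge $n$* is a trigonometric polynomial $F$ in the angles of the star of 0, with $F(\theta+a)=e^{ina}F(\theta)$ for constant $a$. Write $F(x)$ for its translate. Spins have charge $\pm1$, and chiralities have charge 0. Let $\langle\cdot\rangle$ be any limit of Gibbs measures on growing square tori.

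**Theorem 2.** *Fix $n_0$ and let $\tau\le\tau_0(n_0)$. Each observable of charge $|n|\le n_0$ has amplitudes*

$$z_F(\sigma)=F(\theta^\sigma)+o(1),\qquad z_{\bar F}=\overline{z_F},$$

*with the following property. Let $F_1,\dots,F_p$ have charges $|n_i|\le n_0$ summing to zero. Let the mutual distances of $x_1,\dots,x_p$ lie in $[r,Rr]$, with $R$ fixed. Then, as $r\to\infty$,*

$$\Big\langle\prod_iF_i(x_i)\Big\rangle=\frac12\sum_{\sigma=\pm1}\prod_iz_{F_i}(\sigma\epsilon_{x_i})\prod_{i<k}|x_i-x_k|^{n_in_k/K}+O(r^{-\alpha}),\tag{14}$$

*where $|\cdot|$ is the Euclidean norm.*

For small $\tau$ we have $1/K<\alpha$. In particular, as $x\to\infty$ through even sites,

$$\langle\cos(\theta_0-\theta_x)\rangle\sim a\,|x|^{-1/K},\qquad a=1+o(1),$$

while $\langle\chi_0\chi_x\rangle$ tends to $12+o(1)$. Spin QLRO and chiral LRO therefore coexist. Within each chirality sector, the main term of (14) is the correlator of vertex operators of dimensions $\Delta_{0,n_i}$. Their normalized OPE coefficients equal 1 for charges summing to zero.

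*Proof. One insertion.* To insert $F(x)$ in (3), force $x$ into $X$ with the factor $F(x)(\mathbf 1_x+k_x)$. The polymer containing $x$ then has a *marked* activity $M_j$, with norm $\|M_j\|=\sum_{X\ni x}\Gamma^{|X|_j}\|M_j(X)\|$. In the regrouping, a small marked polymer is always assigned the point $x$. Define the singleton activity

$$I_j(z)=\mathbf 1(D_j(x)\text{ clean})\,z(\sigma)\,E_{(j)}e^{in\varphi_x}.$$

It satisfies $\mathcal L_jI_j(z)=I_{j+1}(z)$ and $\|I_j(z)\|\le\Gamma|z|$, where $|z|=\max_\sigma|z(\sigma)|$. For marked activities of charge $n$, Appendix B proves

$$\|M_{j+1}-\mathcal L_jM_j\|\le C_*\|\Phi_j\|\|M_j\|,\tag{15}$$

$$\mathcal L_jM=I_{j+1}(\hat z)+M',\qquad\|M'\|\le\tfrac14\|M\|,\qquad|\hat z|\le C\ell_{j+1}^{Cn^2/b}\|M\|.\tag{16}$$

Put $z_0(\sigma)=F(\theta^{\sigma\epsilon_x})$. Apply (16) to $M_j-I_j(z_j)$, whose norm we call $y_j$, and set $z_{j+1}=z_j+\hat z$. As in Proposition 1(a), $y_0=o(1)$. For small $\tau$,

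$$y_{j+1}\le\tfrac14y_j+C_*\delta2^{-j}(|z_j|+y_j),\qquad|z_{j+1}-z_j|\le C(3/2)^jy_j.$$

Induction gives $y_j\le(y_0+C_*\delta|z_0|)2^{-j}$. Thus $z_j\to z_\infty=z_0+o(1)$, and

$$\|M_j-I_j(z_\infty)\|=O\big((3/4)^j\big).\tag{17}$$

The construction commutes with complex conjugation.

*Several insertions.* Let $j_*$ be the last scale at which the marks are more than $5\ell_j$ apart. Up to this scale, polymers with one mark have the activities just described.

We claim that the activity carrying any given set of two or more marks has norm $O(2^{-j})$ for $j\le j_*$. Such polymers are large. Their own contribution to the next scale, including attached unmarked polymers, therefore contracts by a factor $\frac14+C_*\delta$ (Appendix B.1). Every other contribution merges polymers with fewer marks. The singletons $I_j(z_j)$ are too far apart to merge by themselves. Each such contribution thus contains a factor $\Phi_j$, a remainder $M_j-I_j(z_j)$, or a polymer with several marks. The claim follows by induction on the number of marks.

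At scale $j_*$, all activities consequently differ by $O(r^{-\alpha})$ from those of a *free model*. This model has $\Phi=0$, no defects, and insertions $z_\infty^{(i)}(\sigma)e^{in_i\varphi_{x_i}}$.

Continue both flows, assigning each marked polymer its own set of sites, until $\ell_j\ge Rr$. This takes a bounded number of steps, so the difference stays $O(r^{-\alpha})$. All marks now lie in one polymer, which we treat as a single insertion of charge zero at $x_1$.

For $n=0$, (16) shows that all products $\mathcal L_k\cdots\mathcal L_j$ are uniformly bounded. By (15) and $\sum_{j\ge j_*}\|\Phi_j\|=O(r^{-\alpha})$, the two flows remain $O(r^{-\alpha})$ apart at every later scale. The final integration in the proof of Theorem 1 then shows that the two expectations differ by $O(r^{-\alpha})$, uniformly in large tori.

In the free model, $\sigma$ is a uniformly distributed global sign. The angular expectation tends to $\exp[b^{-1}\sum_{i<k}n_in_k\,\mathfrak a(x_i-x_k)]$. Here $\mathfrak a(x)=\frac1{4\pi}\log|x|+\mathfrak a_0+O(|x|^{-2})$ is the potential kernel of (13) [12, Sec. 4.4]. Absorbing $e^{-\mathfrak a_0n_i^2/2b}$ into $z_\infty^{(i)}$ gives (14). ∎

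### C. Ordered and disordered phases

The other two rows of the phase diagram follow from standard methods and include $q=6$.

**Proposition 3.** *If $q<\infty$ and $T\le cJ/q^2$, any two plaquettes are in the same one of the $2q$ ground states with probability at least $0.99$. If $T\ge CJ$, the Gibbs state is unique and correlations decay exponentially.*

*Proof.* A plaquette that is not in a ground state has energy at least $cJ/q^2$, by (2). Order the vertices so that each one after the first two completes a triangle with earlier vertices. For $\beta J\ge q^2$, summing spins in reverse order gives $\sum_\theta e^{-\beta H/2}\le q^2C^{N_1N_2}$. Since $Z\ge1$, the probability that all plaquettes are excited is at most $q^2(Ce^{-c\beta J/q^2})^{N_1N_2}$.

The measure is reflection positive in the lines of the $A_8$ lattice. By the chessboard estimate [13], $k$ given plaquettes are all excited with probability at most $(Ce^{-c\beta J/q^2})^k$ in the limit. Adjacent unexcited plaquettes have the same ground state, so the Peierls argument proves the first claim. The second is Dobrushin's criterion [14]. ∎

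## IV. Conclusions and discussions

We have proved that the low-temperature antiferromagnetic XY model on the UJ lattice is a chirally ordered critical phase, and we have determined its conformal data in terms of one coupling $K\approx2\pi J/T$. For large $q$, the clock model has the same phase, with an emergent $U(1)$ symmetry. Its ordered phase gives way to this critical phase at $T\asymp J/q^2$, the scale predicted for ferromagnets in [15]. The duality $K\leftrightarrow q^2/K$ observed in [1] comes from the sum over boundary twists hidden in the dual network.

The proof requires small $\tau$. It does not reach the chirally disordered QLRO phase, the transition temperatures at $q=6$, or the Ising nature of the chiral transition. For these, the evidence of [1,2] remains numerical.

## Appendix A: Gaussian estimates and the initial activity

We use standard interior estimates for harmonic functions. Let $h$ be harmonic on the UJ lattice in a square of radius $R$ about an $A_8$ site, and let $\|dh\|_R$ be the norm of $dh$ there. On the square of radius $\rho$, for $1\le\rho\le0.9R$, we have $|dh|\le CR^{-1}\sup|h|$. Moreover, for $k=0,1,2$ there is a harmonic polynomial $h_k$ of degree at most $k$, equal to $h$ at the centre, with

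$$|d(h-h_k)|\le C\rho^kR^{-k-1}\|dh\|_R.\tag{A1}$$

Indeed, on $A_8$ the function $h$ and its differences are harmonic for the symmetric finite-range walk (13). The Poisson kernel and difference estimates of [12, Sec. 6.3], together with Taylor's formula, give the bounds there. Values on $B_4$ are averages of their neighbours. The polynomials $x_1,x_2,x_1x_2,x_1^2-x_2^2$ are exactly harmonic.

**Lemma 1.** *Let $S\subset S'$ and $U\subset U'$, and suppose $U$ contains every vertex within distance $\ell/4$ of $S$. Then*

$$\frac{N_{S,U'}}{N_{S,U}}\le e^{C\#S/\ell^2},\qquad E_{U'}G_{S,U}\le e^{C\#S/\ell^2}G_{S',U'}.$$

*Proof.* For $e\in S$, the field $v=(P_{U'}-P_U)\mathbf 1_e$ is the gradient of a function harmonic in $U$. Since $P_{U'}-P_U$ is a projection, $\|v\|^2=v_e\le1$. By (A1), $v_e^2\le C\ell^{-2}\|v\|^2$. Hence

$$0\le(P_{U'}-P_U)(e,e)\le C\ell^{-2}.\tag{A2}$$

Interpolating linearly between $P_U$ and $P_{U'}$ in (7) bounds the logarithm of the ratio by $\frac{\gamma}{2(1-\gamma)}\operatorname{tr}[1_S(P_{U'}-P_U)]$. This proves the first inequality. For the second, $E_{U'}E_U=E_{U'}$ gives $E_{U'}G_{S,U}=(N_{S,U'}/N_{S,U})G_{S,U'}$, and $G$ increases with $S$. ∎

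**Proof of Proposition 1(a).** Suppose first that there is no wall at $x$. On the compact set $\sigma_x\chi_x\ge0$, the energy $H_x$ vanishes only at rotations of $\theta^{\sigma_x}$. Near these states, a triangle whose edge angles deviate by $t_e$ has $|\sum e^{i\theta_v}|^2=\frac12\sum t_e^2+O(|t|^3)$. Rounding changes each $t_e$ by $O(1/q)$. It follows that $\beta H_x\ge c\mathcal E_x-C\beta J/q^2$ wherever $w_x\ne0$. If $\mathcal E_x$ stays bounded as $\tau\to0$, the star has no vortex, $p_x=1$, and $\beta H_x=(\frac12-s)\mathcal E_x+o(1)$.

Now suppose $xy$ is a wall and $w_x\ne0$. The two stars share triangles, so they cannot be in ground states of opposite chirality. Compactness gives $H_x+H_y\ge cJ$, and thus $\tilde H_x\ge cJ/8$. Also $\mathcal E_x\le Cb$.

In all cases $w_x\le Ce^{-c_0\mathcal E_x}$, for an absolute constant $c_0\in(0,\frac12]$. Fix $\gamma=1-c_0$. Treating bounded and large $\mathcal E_x$ separately gives

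$$\sup_\omega\,e^{-\gamma\mathcal E_x/2}\,\big|w_xe^{\mathcal E_x/2}-\mathbf 1_xe^{s\mathcal E_x}\big|=o(1).$$

Expanding in $u$ and $s$, we obtain

$$\big|k_x-\mathbf 1_x[u+s(\mathcal E_x-\bar{\mathcal E})]\big|\le(C\delta^2+o(1))\,e^{\gamma\mathcal E_x/2}.\tag{A3}$$

Since $N_{S,U}\le C^{\#S}$, this bounds the singleton term. It also gives $|k_x|\le C\delta e^{\gamma\mathcal E_x/2}$. There are at most $C^m$ polymers of $m$ sites containing 0, each with at most $C^m$ contributing labels. The remaining terms thus have norm at most $\sum_{m\ge2}(C\Gamma\delta)^m\le C_*\delta^2$. ∎

## Appendix B: Estimates for one renormalization step

Write $\ell=\ell_j$ and $\ell'=\ell_{j+1}$.

### 1. Large polymers and products

Suppose $|X|_j=m\ge2$. The centres of the covering squares are connected by steps of length at most $7\ell$. A tour of a spanning tree lists them all in fewer than $2m$ visits. Any eight consecutive squares fit in one square of side $2\ell'$. Hence

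$$|X|_{j+1}\le\lceil m/4\rceil\le m/2.$$

Consider a family $X_1,\dots,X_p$ contributing to $\tilde\Phi(Y)$. The regions $X_i^{2\ell}$ are disjoint, so their conditional expectations and regulators factorize. The labels of the $X_i$ determine the label of $Y$. By Lemma 1, the norm of this term, multiplied by $\Gamma^{|Y|_{j+1}}$, is at most $\prod_ia(X_i)$, where

$$a(X)=C^{|X|_j}\,\Gamma^{|X|_{j+1}}\|\Phi(X)\|.$$

For large $\Gamma$,

$$e^{2|X|_j}a(X)\le C\,\Gamma^{|X|_j}\|\Phi(X)\|\times\begin{cases}1,&X\text{ small},\\ \Gamma^{-1},&X\text{ large}.\end{cases}\tag{B1}$$

Large polymers therefore contribute at most $CL^2/\Gamma\le\frac18$ to the norm of $\mathcal L_j$.

Write $X'\sim X$ if their distance is at most $5\ell'$. At most $C\ell'^2|X|_j|X'|_j$ translates of $X'$ have this property. By (B1),

$$\sum_{X'\sim X}a(X')e^{|X'|_j}\le\vartheta|X|_j,\qquad\vartheta=CL^2\|\Phi\|.$$

Suppose $\vartheta\le1$. Induction on depth, as in [16], bounds the total weight of all trees of polymers attached to $X$ by $e^{\vartheta|X|_j}$. The nonempty ones weigh at most $e^{\vartheta|X|_j}-1\le\vartheta e^{|X|_j}$. Every contributing family has a spanning tree for $\sim$, and the weights of the point assignments sum to one. Summing over the root with (B1) proves Proposition 1(b).

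Taking the marked polymer as root proves (15). With several marked polymers, use a forest rooted at them. Their merged activity is then bounded by a constant times the product of their norms. There is an extra factor $C_*\|\Phi\|$ if an unmarked polymer takes part.

### 2. Small polymers

Fix the assigned point $x$ and put $D=D_{j+1}(x)$. The total norm of the terms assigned to $x$ is

$$w=\sum_{X\ni x\text{ small}}\frac{\|W(X)\|}{\#X}\le\frac{\|W\|}{\Gamma\ell^2}.$$

A singleton remainder of norm $CwL^{-3}$ contributes $\Gamma\ell'^2\cdot CwL^{-3}\le C\|W\|/L$ to $\|W'\|$. This is at most $\|W\|/8$ for large $L$, so it suffices to bound the remainders by $CwL^{-3}$.

**Nonzero total circulation.** Every field $\xi+df$ has circulation at least $2\pi\sqrt b$ in absolute value around each square circuit of radius $\rho\in(3\ell,\ell']$ about $x$. Such a circuit has $8\rho$ edges. By Cauchy–Schwarz, the squared norm of the field on these circuits is at least $\sum_\rho4\pi^2b/(8\rho)\ge b$.

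Let $S',U'$ be the sets attached to $\{x\}$ at scale $j+1$. The circuits lie in $S'\setminus S$, so (7) gives $G_{S,U'}\le e^{-\gamma b/2}G_{S',U'}$. By Lemma 1, these terms have norm at most $Cwe^{-\gamma b/2}\le wL^{-3}$.

**Zero total circulation.** When $D$ is clean, write $\xi=d\psi$ and $\varphi=\psi/\sqrt b$ there. Let $h$ be the harmonic extension of $\psi|_{\partial D}$. Then (9) has the form

$$f_\sigma(h)=\mathbb E\,\Psi_\sigma(h+\zeta),$$

where $\zeta$ is the Dirichlet free field in $D$, and $\Psi_\sigma$ depends only on the field in $\{x\}^{3\ell}$.

Let $a$ be a real constant. Let $g$ be harmonic in $\{x\}^{10\ell}$, with sup norm $|g|$ there. Multiply $g$ by a smooth cutoff equal to 1 on $\{x\}^{6\ell}$ and 0 outside $\{x\}^{7\ell}$, and call the product $\tilde g$. Shifting $\zeta$ gives

$$f_\sigma(a+g)=\mathbb E\big[\Psi_\sigma(a+\zeta)\,e^{\langle d\zeta,d\tilde g\rangle-\langle d\tilde g,d\tilde g\rangle/2}\big].\tag{B2}$$

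This extends $f_\sigma$ to an entire function of complex harmonic $g$.

We have $\|d\tilde g\|\le C|g|$. The Laplacian of $\tilde g$ has zero sum, is bounded by $C|g|/\ell^2$, and is supported between radii $5\ell$ and $8\ell$. Since $m_\lambda=0$ there, the Poincaré inequality on this annulus gives

$$|\langle d\zeta,d\tilde g\rangle|\le C|g|\,\|d\zeta+m_\lambda\|.$$

Fix $X$ and $\lambda$. The exponential in (9) turns the Gaussian weight into $e^{-\|d\zeta+m_\lambda\|^2/2}$. The exponential in (B2) does not depend on $\zeta$ in $U\subset\{x\}^{4\ell}$. By conditioning on the complement of $U$, we may therefore replace $|W(X)|$ by its $\lambda$-term in (8) times $e^{\gamma\|d\zeta+m_\lambda\|_S^2/2}/N_{S,U}$.

The remaining Gaussian integral is a determinant ratio times the exponential of the maximum of its exponent. The ratio is bounded by Lemma 1. The maximum is at most

$$\max_{y\ge0}\big[-\tfrac12(1-\gamma)y^2+C|g|y\big]+C|g|^2\le C|g|^2.$$

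Summing over $X$ and $\lambda$ gives the key bound

$$|f_\sigma(a+g)|\le Cw\,e^{C|g|^2}.\tag{B3}$$

**Clock anisotropy.** The function $a\mapsto f_\sigma(a+g)$ has period $2\pi\sqrt b/q$, which is at most $L^{-3}$ for small $\tau$. It is constant if $q=\infty$. Let $\bar f_\sigma(g)$ be its average over $a$. Cauchy's estimate and (B3) give

$$|f_\sigma(a+g)-\bar f_\sigma(g)|\le CwL^{-3}e^{C|g|^2}.$$

The function $\bar f_\sigma$ is unchanged by adding constants to $g$.

**Taylor expansion.** Let $\Theta$ be the norm of $dh$ on $\{x\}^{\ell'/2}$, and take $g=h-h(x)$. By (A1), on $\{x\}^{10\ell}$,

$$|h-h_k|\le CL^{-k-1}\Theta\qquad(k=0,1,2).$$

Let $f^{(0)},f^{(1)},f^{(2)}$ be the first homogeneous Taylor terms of $\bar f_\sigma$. By Cauchy's estimate they have norm at most $Cw$, and the remainder is at most $Cw|g|^3e^{C|g|^2}$. Conjugation symmetry gives $\bar f_\sigma(g)=\bar f_{-\sigma}(-g)$, so $f^{(0)}$ and $f^{(2)}$ do not depend on $\sigma$.

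Quarter-turn symmetry forces $f^{(1)}$ to vanish on harmonic polynomials of degree at most 2. Thus

$$f^{(1)}(g)=f^{(1)}(h-h_2)=O(wL^{-3}\Theta).$$

The same symmetry makes $f^{(2)}$ isotropic on linear functions. Hence $f^{(2)}(h_1)=\hat s\,\mathcal E_x(dh_1)$ for a number $|\hat s|\le Cw\ell^2$. Using (A1) again,

$$f^{(2)}(g)=\hat s\,\mathcal E_x(dh)+O(wL^{-3}\Theta^2).$$

By (A2), $E_{(j+1)}\mathcal E_x-\bar{\mathcal E}=\mathcal E_x(dh)+c_{j+1}$, with a constant $c_{j+1}=O(\ell'^{-2})$. Put $\hat u=f^{(0)}-\hat sc_{j+1}$, so that $|\hat u|\le Cw$. For large $L$, the preceding bounds combine to

$$|f_\sigma(h)-V_{j+1}(\hat u,\hat s)(\{x\})|\le CwL^{-3}e^{\gamma\Theta^2/2}.$$

Taking $f=0$ in (7) bounds $e^{\gamma\Theta^2/2}$ by the regulator for the edges of $\{x\}^{\ell'/2}$ and the interior of $D$. By Lemma 1, its singleton norm is at most $C$. Also $\ell^2|\hat u|+|\hat s|\le C\|W\|/\Gamma\le\|W\|$. This proves Proposition 1(d).

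The identity in Proposition 1(c) follows from $E_{(j+1)}E_{(j)}=E_{(j+1)}$. Its norm bound is immediate at scale 0. At later scales it follows from $|\mathcal E_x(dh)+c_{j+1}|\le C\ell'^{-2}(1+\Theta^2)$.

**Marked polymers.** Here $w\le\|M\|/\Gamma$, and a remainder $Cw/L$ suffices because the norm has no area factor. The circulation estimate and (B3) used no symmetry and still hold. They give

$$|f_\sigma(h)-f_\sigma(h(x))|\le CwL^{-1}e^{\gamma\Theta^2/2}.$$

For charge $n$, the function $a\mapsto e^{-ina/\sqrt b}f_\sigma(a)$ has period $2\pi\sqrt b/q$ and derivative $O(w)$. It therefore equals its average $\tilde z(\sigma)=O(w)$ up to $O(wL^{-3})$.

Finally, $E_{(j+1)}e^{in\varphi_x}=e^{inh(x)/\sqrt b}\,e^{-n^2v/2b}$, where $v=\mathbb E\zeta_x^2\le C\log\ell'$. Taking $\hat z=e^{n^2v/2b}\tilde z$ proves (16). ∎
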